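\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cN}{\mathcal N}

\title[The semismooth Hauptvermutung]{The Hauptvermutung for semismooth homeomorphisms of polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every semismooth bi-Lipschitz homeomorphism between compact polyhedra is a uniform limit of piecewise linear homeomorphisms, with no restriction on the dimension or on the singularities. In particular, the Hauptvermutung holds for DC homeomorphisms of arbitrary compact polyhedra. We also triangulate compact sets which are locally semismooth images of polyhedra. Both results come from a covering by balls in uniform general position, whose nerve recovers the piecewise linear type.
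\end{abstract}

\maketitle

\section{Introduction}

The Hauptvermutung of Steinitz and Tietze asserted that homeomorphic polyhedra are piecewise linearly (PL) homeomorphic; see \cite{Ra} for its history. It is true up to dimension three \cite{Br}. Milnor \cite{Mil} disproved it for singular polyhedra by means of Reidemeister torsion, and Kirby and Siebenmann \cite{KS} disproved it for manifolds of dimension at least five. By a theorem of Sullivan \cite{Su}, the latter counterexamples are even bi-Lipschitz homeomorphic. This leaves the problem of how regular a homeomorphism must be in order to preserve the PL type.

Positive answers were given by Whitehead \cite{Wh} for piecewise smooth homeomorphisms, by Shiota and Yokoi \cite{SY} for subanalytic ones, and by Shiota \cite{Sh} in o-minimal structures. In all these cases the map is smooth on finitely many strata. This fails for DC maps, whose components are locally differences of convex functions, and which may have creases along a dense family of hypersurfaces. Such maps occur in the singular spaces of Alexandrov geometry \cite{Pe}, and Kapovitch \cite[Question 1.3]{Ka} asked how the DC category compares with the PL and the topological ones. See also \cite[Section 1.4]{Fu}.

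We show that a pointwise condition of first order is sufficient, for all compact polyhedra. A Lipschitz map $u:Y\to\R^N$ on a polyhedron is called \emph{semismooth} if for every $y\in Y$ and $\e>0$ there is $d>0$ such that
\begin{equation}\label{eq:ss}
\bigl|\,t\,(u\circ c)'(t)-\bigl(u(c(t))-u(y)\bigr)\bigr|\le \e t\qquad\text{for almost all } t,
\end{equation}
for every straight unit speed segment $c$ in $Y$ of length at most $d$ with $c(0)=y$. In other words, tangents and secants of the image of a ray agree to first order. The notion comes from optimization theory \cite{Mif}, \cite{QS}, where directional differentiability is required in addition. Piecewise $C^1$ maps, DC maps and Lipschitz subanalytic maps are all semismooth (see Section \ref{sec:prelim}).

Our main theorem is the following.

\begin{theorem}\label{thm:haupt}
Let $h:Y\to X$ be a semismooth bi-Lipschitz homeomorphism between compact polyhedra. Then
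\begin{enumerate}
\item $h$ is a uniform limit of PL homeomorphisms $Y\to X$;
\item if $Y_1,\dots,Y_m$ are subpolyhedra of $Y$ such that each $h(Y_a)$ is a subpolyhedron of $X$, then these PL homeomorphisms can be chosen to map each $Y_a$ onto $h(Y_a)$.
\end{enumerate}
\end{theorem}

Since the homeomorphism group of a compact polyhedron is locally contractible \cite{Si}, it follows that $h$ is isotopic to a PL homeomorphism.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Compact polyhedra, or compact polyhedral pairs, which are DC homeomorphic are PL homeomorphic. In particular, Milnor's polyhedra are not DC homeomorphic.
\item Closed smooth $4$-manifolds related by a bi-Lipschitz homeomorphism which is semismooth in charts are diffeomorphic.
\end{enumerate}
\end{corollary}

The same method gives the existence of triangulations.

\begin{theorem}\label{thm:tri}
Let $X\subset\R^N$ be compact. Suppose that $X$ is covered by the relative interiors of the images of finitely many semismooth bi-Lipschitz embeddings $u_a:Y_a\to X$ of compact polyhedra. Then $X$ is homeomorphic to a finite simplicial complex, every point of which has a neighborhood PL homeomorphic to an open subset of some $Y_a$.

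In particular, a closed manifold having an atlas with locally Lipschitz semismooth transition maps admits a PL structure.
\end{theorem}

\begin{remark}
By \cite{KS} and \cite{Su}, semismoothness cannot be omitted from either theorem in dimensions at least five. For Lipschitz $4$-manifolds, see \cite{DS}. Because of the bi-Lipschitz hypothesis, Theorem \ref{thm:haupt} does not contain the results of \cite{SY} and \cite{Sh}. We do not prove that the triangulation in Theorem \ref{thm:tri} can be chosen semismooth.
\end{remark}

To prove these theorems, we read off the PL type of $Y$ from its image alone. A finite family of balls in $\R^N$ has a \emph{dual complex}, which is the nerve of the parts of the balls lying in their power cells. We call the family \emph{regular} if it is in general position with a margin depending only on $N$ (see Section \ref{sec:cover}).

\begin{theorem}\label{thm:nerve}
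Let $u:Y\to\R^N$ be a semismooth bi-Lipschitz embedding of a compact polyhedron. There is a function $\delta:u(Y)\to(0,\infty)$ with the following property. If $u(Y)$ is covered by a regular family of balls $B(x_j,\rho_j)$ with $x_j\in u(Y)$ and $\rho_j\le\delta(x_j)$, then the dual complex of the family is PL homeomorphic to $Y$.
\end{theorem}

The function $\delta$ has no continuity and no positive lower bound. We therefore need the following version of Cousin's covering lemma.

\begin{theorem}\label{thm:cover}
For every compact $X\subset\R^N$ and every function $\delta:X\to(0,\infty)$, there is a regular family of balls $B(x_j,\rho_j)$ covering $X$ with $x_j\in X$ and $\rho_j\le\delta(x_j)$.
\end{theorem}

Triangulation by Voronoi cells goes back to Cairns \cite{Ca} and was developed in \cite{ES}, and the dual complex is due to Edelsbrunner \cite{Ed}. Cheng, Dey and Ramos used weights to remove degenerate simplices on smooth manifolds \cite{CDR1}, and balls to protect the singular curves of piecewise smooth complexes in $\R^3$ \cite{CDR2}. Gaining transversality by successive perturbations is also a familiar device; see for instance \cite{Do}. What is needed here is a margin which does not deteriorate with the number of scales, so that no stratification of the map is required.

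Section \ref{sec:prelim} collects facts on cones, semismooth maps and power cells. Regular families are constructed in Section \ref{sec:cover}. In Section \ref{sec:cone} we show that their cells pull back to cones in $Y$, and in Section \ref{sec:proof} we deduce the remaining theorems. A uniform version of Sard's theorem, used in Section \ref{sec:cover}, is proved in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{RS} for PL topology. Polyhedra are compact subsets of Euclidean spaces and carry the Euclidean distance. Open and closed balls are denoted by $B(x,r)$ and $\bar B(x,r)$.

\subsection{Coverings by cones}

Let $K$ be a finite simplicial complex, whose simplices we regard as sets of vertices. The dual cell $D(I)$ of $I\in K$ is the cone, with apex the barycenter of $I$, over $\bigcup_{J\supsetneq I}D(J)$. The cone over the empty set is a point. For a finite covering $\{Q_i\}$ of a space, we set
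\[
Q_I=\bigcap_{i\in I}Q_i,\qquad \partial Q_I=\bigcup_{J\supsetneq I}Q_J .
\]

\begin{lemma}[cf.\ \cite{Mc}]\label{lem:cones}
Let $Y$ be covered by subpolyhedra $Q_i$, with nerve $K$. Suppose that for every $I\in K$ the pair $(Q_I,\partial Q_I)$ is PL homeomorphic to a cone and its base. Then there is a PL homeomorphism $\Phi:|K|\to Y$ with $\Phi(D(I))=Q_I$ for all $I\in K$. The same holds for compact metric spaces, closed coverings and homeomorphisms.
\end{lemma}

\begin{proof}
The sets $Q_I\setminus\partial Q_I$ partition $Y$. By downward induction on $I$, the map $\Phi$ is a homeomorphism from the base of $D(I)$ onto $\partial Q_I$, and we extend it conewise.
\end{proof}

Note that the construction of $\Phi$ on $D(I)$ uses only the sets $Q_J$ with $J\supset I$.

\subsection{Semismooth maps}

A map which is $C^1$ on each closed simplex of a triangulation is clearly semismooth. Let $\varphi$ be a convex function defined near $y$, and let $c$ be a unit speed segment from $y$. Then
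\[
\varphi(c(t))-\varphi(y)\le t(\varphi\circ c)'(t)\le\varphi(c(2t))-\varphi(c(t)),
\]
and both sides equal $t\varphi'(y;c'(0))+o(t)$, uniformly in $c'(0)$. Hence DC maps are semismooth. More generally, so is every map which is, on each closed simplex, a difference of Lipschitz convex functions in each component. For Lipschitz subanalytic and definable maps, see \cite{BDL}.

\begin{lemma}\label{lem:dini}
Let $u:Y\to\R^N$ be $L$-Lipschitz, and suppose that \eqref{eq:ss} holds along a segment $[y,w]\subset Y$. Let $\alpha$ be a curve in $Y$ through $w=\alpha(0)$ such that $\alpha$ and $u\circ\alpha$ are differentiable at $0$. Then
\[
|(u\circ\alpha)'(0)-(u(w)-u(y))|\le\e|w-y|+L|\alpha'(0)-(w-y)| .
\]
\end{lemma}

\begin{proof}
Put $w_s=w-s(w-y)$ for small $s>0$. Integrating \eqref{eq:ss} from $w_s$ to $w$ gives
\[
\bigl|s^{-1}(u(w)-u(w_s))-(u(w)-u(y))\bigr|\le\e|w-y|+o(1).
\]
Moreover, $|u(\alpha(-s))-u(w_s)|\le Ls|\alpha'(0)-(w-y)|+o(s)$.
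\end{proof}

Applying the lemma to the image of a segment, we see that a composition of semismooth maps is semismooth. In particular, we may precompose with PL homeomorphisms, and thus assume that $Y$ is a subcomplex of the standard simplex in $\R^V$, where $V$ is a finite set. We write $\supp w=\{a\in V\mid w_a\ne0\}$.

\subsection{Power cells}

Given finitely many balls $B_j=B(x_j,\rho_j)$ in $\R^N$, indexed by positive integers, we set
\[
\pi_j(x)=|x-x_j|^2-\rho_j^2,\qquad P_I=\{x\in\R^N\mid \pi_i(x)=\min_j\pi_j(x)\text{ for all } i\in I\}.
\]
Since $\pi_j-\pi_i$ is affine, $P_I$ is a convex polyhedral set. The \emph{dual complex} $K$ consists of the nonempty sets $I$ such that $P_I$ contains a point where $\min_j\pi_j\le0$. If $x\in P_I$ lies in some ball of the family, then $I\in K$, and $x\in B_i$ for every $i\in I$.

\section{Existence of regular coverings}\label{sec:cover}

A finite family $(F_j)$ of smooth functions is \emph{$\eta$-transversal} on a set $D$ if, at every $p\in D$ where $|F_j(p)|<\eta$ for all $j$, we have $|\sum_j a_j\nabla F_j(p)|\ge\eta|a|$ for all real vectors $a=(a_j)$.

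We consider finite families of balls $B_j$, each given with a \emph{scale} $r_j$ such that $r_j^2\le\rho_j^2\le2r_j^2$. For $r>0$ and $r_j\ge r$, define functions of $(\xi,\tau)\in\R^N\times\R$ by
\[
F^r_j(\xi,\tau)=\frac{\pi_j(r\xi)-r^2\tau}{r\,r_j},\qquad F^r_0(\xi,\tau)=-\tau .
\]
Put $D=\R^N\times[-2,0]$. With $x=r\xi$, we have
\begin{equation}\label{eq:grad}
\nabla F_j^r=\Bigl(\frac{2(x-x_j)}{r_j},\,-\frac r{r_j}\Bigr).
\end{equation}
At a point of $D$ where $|F_j^r|<1$, we have $\pi_j(x)<r_j^2$, and hence
\begin{equation}\label{eq:near}
|x-x_j|<2r_j .
\end{equation}

\begin{definition}\label{def:reg}
The family is \emph{$(\eta,\theta)$-regular} if the following hold.
\begin{enumerate}
\item If $r_k<r_j$, then $r_k\le\theta r_j$.
\item Let $J\subset\{0\}\cup\{j\mid r_j\ge r\}$ contain an index $j\neq 0$ with $r_j=r$. Then $(F^r_j)_{j\in J}$ is $\eta$-transversal on $D$.
\end{enumerate}
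It is \emph{regular} if this holds for the constants $\eta=\eta(N)$ of Proposition \ref{prop:cover} and $\theta=\theta(N)$ of Lemma \ref{lem:center}.
\end{definition}

\subsection{Construction of the balls}

Theorem \ref{thm:cover} is a special case of the following.

\begin{proposition}\label{prop:cover}
There is $\eta=\eta(N)\in(0,1]$ such that for every $\theta\in(0,1)$, every compact $X\subset\R^N$ and every $\delta:X\to(0,\infty)$, some $(\eta,\theta)$-regular family of balls with $x_j\in X$ and $\rho_j\le\delta(x_j)$ covers $X$.
\end{proposition}

\begin{proof}
Put $M=17^N+N+1$ and $\beta=2^{-M}$. With the function $\mu$ of Lemma \ref{lem:sard}, define $\eta_0=1$ and $\eta_m=\mu(\eta_{m-1}/2,\beta)\le\eta_{m-1}/2$. We add balls one at a time, keeping the following property.
\begin{itemize}
\item[$(*)$] If $J$ is as in Definition \ref{def:reg}(2), has at most $N+2$ elements, and has $m$ nonzero elements, then $(F_j^r)_{j\in J}$ is $\eta_m$-transversal on $D$.
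\end{itemize}
This implies Definition \ref{def:reg}(2) with $\eta=\eta_{N+2}$. Indeed, $N+2$ vectors in $\R^{N+1}$ are dependent, so for larger sets $J$ the functions are nowhere simultaneously less than $\eta$ in absolute value.

The balls are added in stages $n=1,2,\dots$, and the balls of stage $n$ will cover $A_n=\{\delta\ge1/n\}$. Call the finitely many balls of the earlier stages \emph{old}.

Suppose that the boundary spheres of a set $J$ of $m\le N+1$ old balls have a common point $x$. Let $r'$ be the smallest scale in $J$. We apply $(*)$ to $J\cup\{0\}$ at $(x/r',0)$, choosing the coefficient of $\nabla F_0^{r'}$ so as to cancel the last component in \eqref{eq:grad}. This shows that $m\le N$ and
\[
\Bigl|\sum_{j\in J}a_j\,\frac{2(x-x_j)}{r_j}\Bigr|\ge\eta_m|a| .
\]
If $|F_j^r|<1$ at a point of $D$, then $|\pi_j(r\xi)|\le3rr_j$, which tends to $0$ with $r$. By compactness and \eqref{eq:grad}, all sufficiently small $r>0$ therefore have the following properties.
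\begin{itemize}
\item[(a)] If $J$ consists of $m\le N+1$ old indices and possibly $0$, then $(F_j^r)_{j\in J}$ is $(\eta_m/2)$-transversal on $D$.
\item[(b)] A closed ball of radius $2r$ meets at most $N$ of the sets $\{|\pi_j|\le3rr_j\}$ with $j$ old.
\end{itemize}
Choose such an $r$, smaller than $1/(2n)$ and than $\theta$ times every old scale. The balls of stage $n$ have scale $r$, and their centers form a maximal $r/2$-separated subset of $A_n$. They are finite in number and cover $A_n$, and they satisfy $\rho_k\le\delta(x_k)$, however we choose $\rho_k^2=s_kr^2$ with $s_k\in[1,2]$.

We choose the numbers $s_k$ successively. We have
\[
F_k^r=|\xi-x_k/r|^2-\tau-s_k,
\]
and by \eqref{eq:near} we have $|F_k^r|\ge1$ on $D\setminus D_k$, where $D_k=\bar B(x_k/r,2)\times[-2,0]$. Call an index $j$ \emph{relevant} if it is $0$ or belongs to a ball already chosen, and $|F_j^r|<1$ somewhere on $D_k$. There are at most $17^N$ relevant indices of scale $r$, since their centers lie in $B(x_k,4r)$. By (b), there are at most $M$ relevant indices in all. By \eqref{eq:grad} and \eqref{eq:near}, the relevant functions are polynomials of degree at most two in $(\xi-x_k/r,\tau)$, with coefficients at most $100$ in absolute value.

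We must arrange $(*)$ for the sets $J=J'\cup\{k\}$. If $J'$ contains an index which is not relevant, there is nothing to prove. Otherwise, if $J'$ has $m-1$ nonzero elements, it is $(\eta_{m-1}/2)$-transversal by $(*)$ or by (a). Lemma \ref{lem:sard} then shows that $(*)$ holds for $J$ unless $s_k$ lies in a set of measure less than $\beta$. There are at most $2^M$ such sets $J'$, so a suitable $s_k$ exists.

The balls of all stages form an open covering of $X=\bigcup_nA_n$. Hence finitely many stages already cover $X$.
\end{proof}

\subsection{Centers of cells}

For each $I\in K$, fix an index $i=i(I)\in I$ of smallest scale, and put $r=r_i$. Set
\[
\cN(I)=\{j\mid r_j\ge r,\ |x_j-x_i|\le5r_j\},\qquad e_j=\frac{x_j-x_i}{r_j}.
\]
We show that $P_I$ has a point which is far from its boundary, and which is reached from $x_i$ along the vectors $e_j$.

\begin{lemma}\label{lem:center}
There are positive constants $\theta<1$, $c$ and $C$, depending only on $N$, such that the following hold for every $(\eta(N),\theta)$-regular family and every $I\in K$.
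\begin{enumerate}
\item $I\subset\cN(I)$, $|I|\le N+1$, and $|\sum_{j\in I\setminus\{i\}}a_je_j|\ge c|a|$ for all $a$.
\item There is a point $z\in P_I$ of the form
\[
z=x_i+r\sum_{j\in\cN(I)}c_je_j,\qquad \sum_j|c_j|\le C,
\]
such that $\pi_k>\pi_i$ on $\bar B(z,cr)$ for every $k\notin I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $F_j=F_j^r$. For $r_j\ge r$, the function
\begin{equation}\label{eq:affine}
F_j-\frac r{r_j}F_i=\frac{(\pi_j-\pi_i)(r\xi)}{r\,r_j}
\end{equation}
is affine, with gradient $(-2e_j,0)$.

Let $x$ minimize $\pi_i$ on the convex polyhedral set defined by $\pi_j=\pi_i$ for $j\in I$ and $\pi_j\ge\pi_i$ for $r_j\ge r$. This set contains $P_I$, and $I\in K$, so $p=(x/r,\pi_i(x)/r^2)$ lies in $D$. All the numbers $F_j(p)$, including $F_0(p)$, are nonnegative, and they vanish for $j\in I$. Let $J\supset I$ be the set of $j$, possibly including $0$, with $F_j(p)<\eta$.

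By transversality, $|J|\le N+1$. By \eqref{eq:near}, $J\setminus\{0\}\subset\cN(I)$. By transversality and \eqref{eq:affine},
\begin{equation}\label{eq:indep}
\Bigl|\sum_{j\in J\setminus\{0,i\}}a_je_j\Bigr|\ge\frac\eta2|a| .
\end{equation}
This proves (1).

In the rest of the proof, ``bounded'' means bounded in terms of $N$. Since $x$ is a minimizer, $x-x_i$ is a linear combination of the gradients of the active constraints. By \eqref{eq:indep}, $(x-x_i)/r$ is therefore a combination of the $e_j$, $j\in J\setminus\{0\}$, with bounded coefficients.

By transversality, there is a combination $q=(q',q'')$ of the vectors $\nabla F_j(p)$, $j\in J$, with bounded coefficients, such that
\[
dF_j(q)=0\quad(j\in I),\qquad dF_j(q)=1\quad(j\in J\setminus I).
\]
Put $z=x+srq'$, where $s>0$. Since
\[
\frac{x-x_j}{r_j}=\frac r{r_j}\cdot\frac{x-x_i}r-e_j,
\]
\eqref{eq:grad} shows that $z$ has the required form.

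At $\xi=z/r$, the function \eqref{eq:affine} vanishes for $j\in I$. It is at least $s$ for $j\in J\setminus(I\cup\{0\})$, and at least $\eta-10s|q'|$ for $j\in\cN(I)\setminus J$. Moreover,
\[
-\pi_i(z)/r^2=(F_0-F_i)(p+sq)=F_0(p)+s\,dF_0(q)-s^2|q'|^2 ,
\]
where either $dF_0(q)=1$ or $F_0(p)\ge\eta$. Fixing first $s=s(N)$ and then $c=c(N)$ small, we obtain
\[
\pi_i\le-sr^2/4,\qquad \pi_k>\pi_i\quad(k\in\cN(I)\setminus I)
\]
on $\bar B(z,cr)$.

It remains to consider $k\notin\cN(I)$. If $r_k\ge r$, then $B_k$ is disjoint from $B_i$, so $\pi_k\ge0>\pi_i$ on $\bar B(z,cr)$. If $r_k<r$, then $\pi_k\ge-2\theta^2r^2$ everywhere, and it suffices to take $8\theta^2<s$. In particular, $z\in P_I$.
\end{proof}

\section{Conical cells}\label{sec:cone}

Throughout this section, $Y\subset\R^V$ is a subcomplex of the standard simplex, and $u:Y\to\R^N$ is a semismooth $L$-bi-Lipschitz embedding. We use a large constant $R$ and a small constant $\e$. They are fixed in this order in the proof of Proposition \ref{prop:cone}, and depend only on $N$, $L$ and $V$.

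For $y\in Y$, choose $d(y)>0$ such that $2d(y)\le y_a$ for all $a\in\supp y$, and such that \eqref{eq:ss} holds for the segments from $y$ of length at most $2d(y)$. Then
\begin{equation}\label{eq:star}
\supp w\supset\supp y\quad\text{and}\quad[y,w]\subset Y\qquad\text{for } w\in Y\cap\bar B(y,d(y)).
\end{equation}
Define $\delta_u(u(y))=d(y)/R$.

Let $X\supset u(Y)$ be a compact set, covered by a regular family of balls such that $\rho_j\le\delta_u(x_j)$ whenever $x_j\in u(Y)$. For these $j$, put $y_j=u^{-1}(x_j)$, so that $Rr_j\le d(y_j)$.

\subsection{PL approximation}

We first approximate $u$ by a PL map, which need not be injective. By a \emph{linear part} of a PL map at $w$ we mean its differential on any $|V|$-dimensional simplex of linearity containing $w$.

\begin{lemma}\label{lem:approx}
There is $L_1=L_1(L,V)\ge1$ with the following property. For every $\gamma>0$ there is a PL map $f$ from a neighborhood of $Y$ in $\R^V$ to $\R^N$ such that $|f-u|\le\gamma$ on $Y$, every linear part $A$ of $f$ at a point $w\in Y$ has norm at most $L_1$, and
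\begin{equation}\label{eq:radial}
|A(w-y_j)-(f(w)-x_j)|\le2\e Rr_j\qquad\text{if } |w-y_j|\le Rr_j .
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu>0$ be small, and let $\Omega$ be the open $\nu$-neighborhood of $Y$ in $\R^V$. For $w\in\Omega$, put
\[
\kappa(w)_a=\frac{(w_a-\nu)_+}{\sum_b(w_b-\nu)_+}.
\]
If $w'\in Y$ and $|w-w'|<\nu$, then $\supp\kappa(w)\subset\supp w'$. Thus $\kappa(w)\in Y$. Moreover, $\kappa(w)=w+O(\nu)$, and the local Lipschitz constant of $\kappa$ is bounded in terms of $V$. Put $\tilde u=u\circ\kappa$.

Let $w$ lie within $\nu$ of $Y\cap\bar B(y_j,Rr_j)$. Suppose that $\tilde u$ is differentiable at $w$ and that no coordinate of $w$ equals $\nu$. If $w_a>\nu$, then the derivative of $(w_a-\nu)_+$ in the direction $w-y_j$ is $w_a-(y_j)_a$. If $w_a<\nu$, this derivative is $0$; in that case $(y_j)_a=0$ for small $\nu$, and $|w_a|<\nu$. Since $\sum_a(w_a-(y_j)_a)=O(\nu)$, it follows that
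\[
D\kappa(w)(w-y_j)=\kappa(w)-y_j+O(\nu).
\]
Lemma \ref{lem:dini}, applied to $\alpha(s)=\kappa(w+s(w-y_j))$ and the segment $[y_j,\kappa(w)]$, gives
\[
|D\tilde u(w)(w-y_j)-(\tilde u(w)-x_j)|\le\e Rr_j+O(\nu).
\]
Fix $\nu$ so small that the terms $O(\nu)$ are negligible compared with $\gamma$ and with all the numbers $\e Rr_j$.

The last inequality holds almost everywhere near $Y\cap\bar B(y_j,Rr_j)$. It therefore persists, with an arbitrarily small additional error, when $\tilde u$ is mollified at a sufficiently small scale. Finally, interpolate the mollified map linearly on a fine rescaling of a fixed periodic triangulation of $\R^V$. Near $Y$, the values and the linear parts of the interpolation converge uniformly to the values and the differentials of the mollified map.
\end{proof}

We take $\gamma$ so small that $\gamma<r_j/2$ for all $j$, and that the closed $\gamma$-neighborhood of $X$ is covered by the balls. Put
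\[
Q_I=Y\cap f^{-1}(P_I).
\]
The subpolyhedra $Q_i$ cover $Y$. By the last remark of Section \ref{sec:prelim},
\begin{equation}\label{eq:small}
Q_I=\emptyset\quad(I\notin K),\qquad u(Q_i)\subset\bar B(x_i,2r_i).
\end{equation}

\subsection{The cone structure}

\begin{proposition}\label{prop:cone}
Let $I\in K$ and $i=i(I)$, and suppose that $x_j\in u(Y)$ for all $j\in\cN(I)$.
\begin{enumerate}
\item $(Q_I,\partial Q_I)$ is PL homeomorphic to a cone and its base. In particular, $Q_I$ is not empty.
\item Let $Y_0$ be a subcomplex of $Y$. If $y_i\notin Y_0$, then $Q_I\cap Y_0$ is empty. Otherwise, it is the subcone over $\partial Q_I\cap Y_0$.
\item $u^{-1}(P_I)$ is a topological cone over $\bigcup_{J\supsetneq I}u^{-1}(P_J)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $r=r_i$ and $y=y_i$, and let $z$, $c_j$, $c$, $C$ be as in Lemma \ref{lem:center}. Set
\[
C_1=5LC+2L+1,\qquad C_2=8L_1C_1,\qquad C_3=5L\sqrt N/c,
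\]
\[
R_1=4C_1+C_2C_3,\qquad R=R_1+5L .
\]
We write $O(\e)$ for a quantity bounded by $\e$ times a constant depending only on $N$, $L$ and $V$. The number $\e$ is chosen small enough for the finitely many estimates below. Let $W=Y\cap\bar B(y,R_1r)$.

\emph{Step 1: translations.} For $j\in\cN(I)$, put $v_j=(y_j-y)/r_j$, so that $|v_j|\le5L$. Every $w\in W$ satisfies $|w-y_j|\le Rr_j$. Subtracting the inequalities \eqref{eq:radial} for $i$ and $j$, we obtain
\begin{equation}\label{eq:trans}
Av_j=e_j+O(\e)
\end{equation}
for every linear part $A$ of $f$ at a point of $W$.

By \eqref{eq:star}, $\supp y_j\subset\supp y$. Hence $v_j$ is parallel to the open simplex $\sigma$ of $Y$ containing $y$. Let $\hat Y$ be the union of the rays from $y$ with an initial segment in $Y$. It agrees with $Y$ in $\bar B(y,d(y))$, and it is invariant under translations parallel to $\sigma$.

Put $z'=y+r\sum_jc_jv_j$. This is a point of $\sigma$ with $|z'-y|\le C_1r$. By \eqref{eq:radial} for $i$ and by \eqref{eq:trans},
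\begin{equation}\label{eq:center}
A(w-z')=f(w)-z+O(\e r)\qquad(w\in W).
\end{equation}
In particular, $f(z')=z+O(\e r)$. By \eqref{eq:small}, $Q_I\subset\bar B(z',2C_1r)$.

\emph{Step 2: solving the equations of $P_I$.} Let $E$ be the span of the $e_j$, $j\in I\setminus\{i\}$, and let $\Pi$ be the orthogonal projection onto $E$. The equations $\pi_j=\pi_i$, $j\in I$, are equivalent to $\Pi(x-z)=0$. Put $g(w)=\Pi(f(w)-z)$.

Define a linear map $\Lambda:E\to\R^V$ by $\Lambda e_j=v_j$. By Lemma \ref{lem:center}(1) and \eqref{eq:trans}, we have $\|\Lambda\|\le C_3$ and
\begin{equation}\label{eq:Lambda}
A\Lambda a=a+O(\e|a|)\qquad(a\in E).
\end{equation}
Thus $|a|\le2L_1|\Lambda a|$. The set $T=\hat Y\cap(z'+(\Lambda E)^\perp)$ is a polyhedral cone with vertex $z'$, and $\hat Y$ is the orthogonal product $T+\Lambda E$. Let $p:\hat Y\to T$ be the projection.

Let $w\in T$ with $|w-z'|\le3C_1r$. For $|a|\le C_2r$, the point $w+\Lambda a$ lies in $W$. By \eqref{eq:Lambda}, the map
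\[
a\longmapsto a-g(w+\Lambda a)
\]
is $\frac12$-Lipschitz on this ball of $E$, and $|g(w)|\le4L_1C_1r=C_2r/2$. So it has a unique fixed point $a(w)$, which satisfies $|a(w)|\le2|g(w)|$ and is a Lipschitz function of $w$.

Put $\Xi(w)=w+\Lambda a(w)$. Every point of $Q_I$ has the form $w+\Lambda a$ with $w\in T$, $|w-z'|\le2C_1r$ and $|a|\le4L_1C_1r$, and it is a zero of $g$. Hence it equals $\Xi(w)$. Therefore the affine map $p$ is a PL homeomorphism from $Q_I$ onto $p(Q_I)$, with inverse $\Xi$.

\emph{Step 3: rays.} Let $z'+s\omega$, $|\omega|=1$, be a ray of $T$. For $0\le s\le3C_1r$, put
\[
w(s)=\Xi(z'+s\omega)=z'+s\omega+\Lambda a(s).
\]
This curve is piecewise linear, because $g$ is PL. Away from its break points,
\[
s\,w'(s)=w(s)-z'+\Lambda b,\qquad b=s\,a'(s)-a(s)\in E .
\]
Differentiate $g(w(s))=0$ and use \eqref{eq:center} and \eqref{eq:Lambda}. This gives $b+O(\e|b|)=O(\e r)$, so $b=O(\e r)$. Consequently,
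\begin{equation}\label{eq:ode}
s\,(f\circ w)'(s)=f(w(s))-z+O(\e r).
\end{equation}
Also $f(w(0))=z+O(\e r)$.

Let $k\notin I$. If $x_k=x_i$, then $\pi_k-\pi_i$ is a positive constant by Lemma \ref{lem:center}(2), and $k$ imposes no condition. Otherwise, let $\ell_k$ be the signed distance to the hyperplane $\{\pi_k=\pi_i\}$, positive where $\pi_k>\pi_i$. By Lemma \ref{lem:center}(2), $\ell_k(z)\ge cr$. By \eqref{eq:ode}, the function $\lambda_k(s)=\ell_k(f(w(s)))$ satisfies
\begin{equation}\label{eq:lambda}
\lambda_k(0)\ge\frac{cr}2,\qquad s\,\lambda_k'(s)\le-\frac{cr}4\quad\text{wherever }\lambda_k(s)<\frac{cr}2 .
\end{equation}
Thus $\lambda_k$ has at most one zero, and it is negative after that zero.

The point $w(s)$ lies in $Q_I$ exactly when all the $\lambda_k(s)$ are nonnegative. It lies in $\partial Q_I$ when, in addition, one of them vanishes. Since $w(3C_1r)\notin Q_I$, there is $s_\omega>0$ such that $w(s)\in Q_I$ exactly for $s\le s_\omega$, and $w(s)\in\partial Q_I$ exactly for $s=s_\omega$. Hence $p(Q_I)$ is the cone with apex $z'$ over the polyhedron $p(\partial Q_I)$. If $T=\{z'\}$, the same estimate at $s=0$ shows that $Q_I$ is a point and $\partial Q_I$ is empty. This proves (1).

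\emph{Step 4: proof of {\rm(2)} and {\rm(3)}.} Every point of $W$ has support containing $\supp y$. So $W$ misses $Y_0$ if $y\notin Y_0$. If $y\in Y_0$, then $w(0)\in\sigma\subset Y_0$. The support of $w(s)$ does not depend on $s>0$, because the coordinates outside $\supp y$ are those of $s\omega$. This proves (2).

For (3), let $\gamma\to0$, so that $f\to u$ uniformly. The objects $z$, $z'$, $\Lambda$ and $T$ do not depend on $f$. The contractions in Step 2 converge uniformly to those defined by $u$, and so do their fixed points. The first inequality of \eqref{eq:lambda} passes to the limit. So does the integrated form of the second,
\[
\lambda_k(s_2)-\lambda_k(s_1)\le-\frac{cr}4\log\frac{s_2}{s_1}\qquad\text{if }\lambda_k<\frac{cr}2\text{ on }[s_1,s_2].
\]
Hence the conclusions of Steps 2 and 3 hold with $u$ in place of $f$, and $p$ maps the compact set $u^{-1}(P_I)$ homeomorphically onto the cone over $p\bigl(\bigcup_{J\supsetneq I}u^{-1}(P_J)\bigr)$.
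\end{proof}

\section{Uniqueness and existence of triangulations}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:nerve}]
Realize $Y$ as a subcomplex of a standard simplex, and take $\delta=\delta_u$ and $X=u(Y)$. By \eqref{eq:small} and Proposition \ref{prop:cone}(1), the covering $\{Q_i\}$ has nerve $K$ and satisfies the hypothesis of Lemma \ref{lem:cones}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:haupt}]
We prove the following symmetric statement. Let $u:Y\to\R^N$ and $u':Y'\to\R^N$ be semismooth bi-Lipschitz embeddings with the same image $X$. Let $Y_a\subset Y$ and $Y'_a\subset Y'$ be finitely many subpolyhedra with $u(Y_a)=u'(Y_a')$. Then for every $\zeta>0$ there is a PL homeomorphism $\Psi:Y\to Y'$ with $\Psi(Y_a)=Y'_a$ and $|u'\circ\Psi-u|\le4\zeta$. The theorem is the case where $u=h$ and $u'$ is the inclusion of $X$.

We may assume that $Y$ and $Y'$ are subcomplexes of standard simplices, and that the $Y_a$ and $Y_a'$ are subcomplexes. Apply Theorem \ref{thm:cover} to $X$ with
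\[
\delta=\min\{\delta_u,\delta_{u'},\zeta\}.
\]
The dual complex $K$ of the resulting family depends only on the balls. Proposition \ref{prop:cone} and Lemma \ref{lem:cones} give PL homeomorphisms $\Phi:|K|\to Y$ and $\Phi':|K|\to Y'$. Put $\Psi=\Phi'\circ\Phi^{-1}$.

By \eqref{eq:small}, both $u\circ\Phi$ and $u'\circ\Phi'$ map $D(i)$ into $\bar B(x_i,2r_i)$. Hence $|u'\circ\Psi-u|\le4\zeta$.

By Proposition \ref{prop:cone}(2), the set $\Phi^{-1}(Y_a)\cap D(I)$ is empty if $x_{i(I)}\notin u(Y_a)$. Otherwise, it is the cone over its intersection with the base of $D(I)$. The same rule holds for $\Phi'^{-1}(Y'_a)$. By downward induction on $I$, the two sets coincide, so $\Psi(Y_a)=Y_a'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A DC homeomorphism with DC inverse between compact polyhedra is bi-Lipschitz and semismooth, which gives (1).

For (2), let $h:M\to M'$ be the given map, and embed $M'$ smoothly in $\R^N$. Let $\tau$ and $\tau'$ be smooth triangulations of $M$ and $M'$. The symmetric statement above applies to $h\circ\tau$ and $\tau'$, so the triangulations are PL homeomorphic. A PL $4$-manifold has only one smoothing up to diffeomorphism.
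\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tri}]
Choose $\zeta>0$ such that every set $X\cap\bar B(x,10\zeta)$, $x\in X$, lies in some $u_a(Y_a)$. Let $\delta(x)$ be the minimum of $\zeta$ and of the numbers $\delta_{u_a}(x)$ for which $x\in u_a(Y_a)$. Take a covering as in Theorem \ref{thm:cover}, with dual complex $K$.

Let $k$ be a vertex of $K$, and choose $a$ with $X\cap\bar B(x_k,10\zeta)\subset u_a(Y_a)$. If $k\in I\in K$, then $|x_{i(I)}-x_k|\le2\zeta$. So all the centers $x_j$, $j\in\cN(I)$, lie in $u_a(Y_a)$, and so does $X\cap P_I$. Thus Proposition \ref{prop:cone} applies to $u_a$ and to every $I\in K$ containing $k$.

By part (3) of that proposition, the closed covering $\{X\cap P_i\}$ has nerve $K$ and satisfies the topological hypothesis of Lemma \ref{lem:cones}. Hence $X$ is homeomorphic to $|K|$.

By part (1), there is a PL homeomorphism $D(k)\to Q_k\subset Y_a$ which takes the vertex $k$ to the apex. The apex is an interior point of $Q_k$, since $Q_k\setminus\partial Q_k$ is open in $Y_a$. The open star of $k$ in $K$ is PL homeomorphic to arbitrarily small neighborhoods of $k$, and these open stars cover $|K|$. This proves the first assertion.

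Now let $M$ be a closed manifold with a semismooth atlas. Choose finitely many charts $\varphi_a$, and smooth functions $b_a$ with compact support in their images, such that the interiors of the sets $\{b_a\circ\varphi_a=1\}$ cover $M$. The map
\[
\iota=\bigl(b_a\circ\varphi_a,\ (b_a\circ\varphi_a)\,\varphi_a\bigr)_a:M\to\R^N
\]
is a topological embedding. On every cube where $b_a=1$, the map $\iota\circ\varphi_a^{-1}$ is semismooth and bi-Lipschitz. By the first assertion, $M$ is homeomorphic to a PL manifold.
\end{proof}

\section{Appendix: a uniform version of Sard's theorem}\label{sec:app}

Let $D_0=\bar B(0,2)\times[-2,0]\subset\R^{N+1}$. Let $\mathcal P$ be the compact set of polynomials on $\R^{N+1}$ of degree at most two whose coefficients are at most $100$ in absolute value.

\begin{lemma}\label{lem:sard}
For $\lambda,\beta>0$ there is $\mu=\mu(\lambda,\beta)\in(0,\lambda]$, depending also on $N$, with the following property. Let $0\le m\le N+1$ and $F_1,\dots,F_m,G\in\mathcal P$, and suppose that $(F_1,\dots,F_m)$ is $\lambda$-transversal on $D_0$. Then the set of $s\in[1,2]$ for which $(F_1,\dots,F_m,G-s)$ is not $\mu$-transversal on $D_0$ has measure less than $\beta$.
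\end{lemma}

\begin{proof}
Suppose not. Then there are $\mu_n\to0$ and polynomials $F^n=(F^n_1,\dots,F^n_m)$ and $G^n$ whose exceptional sets $S_n$ have measure at least $\beta$. These sets are relatively open in $[1,2]$. Passing to a subsequence, we may assume that $m$ is constant, $F^n\to F$ and $G^n\to G$. The limit $F$ is still $\lambda$-transversal on $D_0$.

By Fatou's lemma, the set $S$ of numbers which lie in infinitely many $S_n$ has measure at least $\beta$. If $s\in S$, compactness gives a point $p\in D_0$ at which $F(p)=0$, $G(p)=s$, and the vectors $\nabla F_1,\dots,\nabla F_m,\nabla G$ are dependent. The first $m$ of these vectors are independent. Thus $s$ is a critical value of $G$ on the manifold of regular zeros of $F$. By Sard's theorem, $S$ has measure zero, a contradiction.
\end{proof}

\end{document}
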